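\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage{geometry}

\title[Expansion and Gaussian bound for hypoelliptic kernels]{Small time expansion and optimal Gaussian bound\\for general hypoelliptic kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\dd}{\mathrm d}
\newcommand{\tim}{\mathsf t}
\newcommand{\cost}{\mathcal C}
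\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}

\begin{document}

\begin{abstract}
We study the kernel of an arbitrary diffusion satisfying H\"ormander's parabolic condition. We show that it has a full small time expansion around the trajectory of the drift, at the scales prescribed by the Lie brackets. For bounded coefficients, it is the sum of a Duhamel series that converges uniformly, even across the points where the brackets degenerate. This extends to general hypoelliptic diffusions the results of Perruchaud on planar kinetic Brownian motion. We also prove a Gaussian upper bound in terms of the exact cost of the associated control problem, with the optimal constant. It covers both the scale of the expansion and that of large deviations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $V_0,\dots,V_m$ be smooth vector fields on a manifold $M$ of dimension $d$, endowed with a smooth positive volume $\dd p$. Our object of study is the Stratonovich equation
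\[ \dd p_t=V_0(p_t)\,\dd t+\sum_{i=1}^mV_i(p_t)\circ\dd W^i_t, \]
started at $p_0$ and killed if it explodes. Its generator is $L=V_0+\frac12\sum_{i\geq1}V_i^2$, and $u_t(p_0,\cdot)$ denotes the density of $p_t$ wherever it exists.

The \emph{weight} $|I|$ of a word $I=(i_1,\dots,i_k)$ in the letters $0,\dots,m$ is its length, with the letter $0$ counted twice. We write $V_{[I]}=[V_{i_1},[\dots,V_{i_k}]]$ and define the filtration
\[ \mathcal E^n_p:=\operatorname{span}\big\{V_{[I]}(p):|I|\leq n,\ I\neq(0)\big\}. \]
\emph{H\"ormander's condition} holds at $p_0$ if $\mathcal E^n_{p_0}=T_{p_0}M$ for some $n$. In that case, let $w_1,\dots,w_d$ be a list in which each $n$ occurs $\dim\mathcal E^n_{p_0}-\dim\mathcal E^{n-1}_{p_0}$ times. Set $Q=\sum w_j$ and $\delta_\tau z=(\tau^{w_j}z_j)_j$ for $z\in\R^d$.

Planar kinetic Brownian motion is the case $M=\R^3$, $V_0=\cos\phi\,\partial_x+\sin\phi\,\partial_y$, $V_1=\partial_\phi$. For this process, Perruchaud \cite{Per} proved that $u$ is the sum of a Duhamel series. He deduced an expansion in which the $n$-th step of the filtration lives at scale $t^{n/2}$, and noted that this principle was conjectural for general hypoelliptic diffusions. We prove it here.
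\medskip

The statement needs coordinates that move with the drift. On $\R\times M$, set $\bar V_0=\partial_t+V_0$, $\bar V_i=V_i$ for $i\geq1$, and $\bar V_I=\bar V_{i_1}\cdots\bar V_{i_k}$. A smooth function $f(t,p)$ has \emph{order at least $n$} if $\bar V_If(0,p_0)=0$ whenever $|I|<n$, the empty word included. A \emph{privileged chart} is a smooth $\R^d$-valued map $\psi(t,p)$, defined near $(0,p_0)$, such that $\psi_j$ has order at least $w_j$ and $\dd_p\psi(0,p_0)$ has Jacobian $1$. Such charts always exist (Lemma~\ref{lem:charts}). We write $P_t$ for the local inverse of $\psi(t,\cdot)$. Finally, let $W^I$ be the iterated Stratonovich integral of $\dd W^{i_1},\dots,\dd W^{i_k}$ over $0<t_1<\dots<t_k<1$, where $W^0_t=t$, and define the random vectors
\[ \Xi_n:=\Big(\sum_{|I|=w_j+n}\bar V_I\psi_j(0,p_0)\,W^I\Big)_{1\leq j\leq d}. \]

\begin{maintheorem}\label{mth:expansion}
Suppose that H\"ormander's condition holds at $p_0$, and let $\psi$ be a privileged chart. There exist Schwartz functions $\check u_n$ on $\R^d$ such that, for all $N$ and $K$,
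\[ u_t\big(p_0,P_t(\delta_{\sqrt t}\,\check p)\big)
 =t^{-Q/2}\Big(\sum_{n=0}^Nt^{n/2}\check u_n(\check p)+O\big(t^{(N+1)/2}(1+|\check p|)^{-K}\big)\Big), \]
uniformly for $t>0$ and $(t,\delta_{\sqrt t}\,\check p)$ in a fixed neighbourhood of the origin. The expansion can be differentiated in $\check p$, and $\check u_n\circ\delta_{-1}=(-1)^n\check u_n$. Moreover, $\check u_0$ is the density of $\Xi_0$, and $\{\check u_0>0\}$ is the interior of its support.
\end{maintheorem}

Nothing is assumed about the drift, the ranks of the $\mathcal E^n$, or the coefficients away from $p_0$. H\"ormander's condition itself cannot be dropped (Proposition~\ref{prop:converse}).
\medskip

Since $Q$ may jump from point to point, Theorem~\ref{mth:expansion} cannot be uniform in $p_0$. The Duhamel series turns out to be uniform nonetheless. Given an integer $s$, let
\[ \Lambda(p,\tau):=\max\ \tau^{|I_1|+\dots+|I_d|}\,\big|\det\big(V_{[I_1]},\dots,V_{[I_d]}\big)(p)\big|, \]
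the maximum being over the words $I_j\neq(0)$ of weight at most $s$. We use the following hypothesis.
\begin{itemize}
\item[(U)] Either $M$ is compact, or $M=\R^d$ with Lebesgue measure and the $V_i$ are bounded with all their derivatives. Moreover, $\inf_p\Lambda(p,1)>0$ for some $s$, which we fix.
\end{itemize}
For fixed $p_0$, the quantity $\Lambda(p_0,\tau)$ is of order $\tau^Q$ as $\tau\to0$. For each integer $r>s$, section~\ref{ssec:approx} constructs an approximate kernel $\widetilde u$ from a universal polynomial diffusion of step $r$. Its error is $E:=(-\partial_t+L^*)\widetilde u$, where $L^*$ acts on the variable $p$.

\begin{maintheorem}\label{mth:Duhamel}
Assume \textup{(U)}, let $r>s$, and set $\kappa=(r+1-s)/2\geq1$. Then
\[ u=\sum_{k\geq0}(E*)^k\widetilde u, \]
where $*$ is the space-time convolution, and over $(0,1]\times M\times M$ we have
\begin{equation}\label{eq:termbound}
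\big|\big((E*)^k\widetilde u\big)_t(p_0,p)\big|\leq\frac{C^{k+1}}{k!}\cdot\frac{t^{\kappa k}}{\Lambda(p_0,\sqrt t)}.
\end{equation}
The derivatives of order at most $\ell$ in $(t,p_0,p)$ of the $k$-th term are bounded by $C_\ell^{k+1}t^{\kappa k-N_\ell}/k!$, where $N_\ell$ depends only on $\ell$, $d$ and $s$. In particular, the series converges uniformly with all its derivatives.
\end{maintheorem}

For planar kinetic Brownian motion, $s=4$ and $\Lambda(p_0,\sqrt t)\asymp t^4$. Taking $r=5$ gives the bound $t^{k-4}$ of \cite{Per}, now with a factorial gain. (Our first term agrees with the one in \cite{Per} to leading order only.)
\medskip

These two results describe the \emph{microscopic} scale. Further away, the relevant quantity is the cost
\[ \cost_t(p_0,p):=\inf\Big\{\int_0^t|\dot h|^2:\ \dot c=V_0(c)+\sum_{i\geq1}\dot h^iV_i(c),\ c_0=p_0,\ c_t=p\Big\}\in[0,\infty]. \]

\begin{maintheorem}\label{mth:Gaussian}
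Assume \textup{(U)}. For every $\theta\in(0,1)$ there exists $C_\theta$ such that, over $(0,1]\times M\times M$,
\[ u_t(p_0,p)\leq\frac{C_\theta}{\Lambda(p_0,\sqrt t)}\exp\Big(-\frac\theta2\,\cost_t(p_0,p)\Big). \]
\end{maintheorem}

Both factors are optimal. We have $\sup_pu_t(p_0,p)\asymp1/\Lambda(p_0,\sqrt t)$ for small $t$, uniformly in $p_0$ (Corollary~\ref{cor:mult}). The value $\theta=1$ already fails for Brownian motion on $\mathbb S^2$, whose kernel at antipodal points is of order $t^{-3/2}\mathsf e^{-\pi^2/2t}$ \cite{Mol}. For planar kinetic Brownian motion, the theorem reads
\[ u_t\big(0,(x,y,\phi)\big)\leq C_\theta\,t^{-4}\exp\Big(-\frac\theta t\,I_{\mathrm{meso}}\Big(\frac xt,\frac yt,\phi\Big)\Big), \]
where $I_{\mathrm{meso}}$ is the \emph{mesoscopic} rate function of \cite{Per}. There is no matching lower bound in general: in this example, both the kernel and the cost vanish at $(t,0,0)$. We do not obtain exact prefactors in the large deviation regime.

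\subsection{Hypoelliptic geometry}

The chart matters in Theorem~\ref{mth:expansion}. The second coordinate of $(W_t,\int_0^tW)$ has size $t^{3/2}$, but it acquires size $t$ if we add to it the square of the first. The filtration, on the other hand, can be read from the kernel without any chart, and so depends only on $L$.

\begin{proposition}\label{prop:converse}
If H\"ormander's condition holds at $p_0$, then $\mathcal E^n_{p_0}$ is the common kernel of the differentials $\dd_pf(0,p_0)$, where $f\in C_c^\infty(\R\times M)$ ranges over the functions such that $\mathbb E[f(t,p_t)^2]=O(t^{n+1})$. If it fails, then for every $N$ and all small $t$, the point $p_t$ lies with probability at least $1/2$ in a set of volume at most $t^N$.
\end{proposition}

In \cite{Per} it is suggested that the first correction to $\check u_0$ should involve curvature, and that kinetic Brownian motion on a surface is the natural test. There $M$ is the unit tangent bundle with its Liouville measure, $V_0$ generates the geodesic flow and $V_1$ rotates the fibres. Let $(x,y)$ be Fermi coordinates along the geodesic issued from $p_0$, and let $\phi$ be the angle with $\partial_x$. The Gauss curvature appears one order later than in the elliptic case.

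\begin{corollary}\label{cor:surface}
Let $\mathsf K$ be the Gauss curvature at the base point of $p_0$. Then
\[ t^4u_t\big(p_0,(t+t^2\check x,t^{3/2}\check y,t^{1/2}\check\phi)\big)
 =\check u_0+t\,\check u_2+t^2\big(\check u_4+\mathsf K\,v\big)+O(t^{5/2}), \]
where the $\check u_n$ are the coefficients of the flat case, and $v$ is a non-zero Schwartz function that does not depend on the surface. In the flat case, $\check u_n=0$ for all odd $n$.
\end{corollary}

\subsection{State of the art}

When the noise alone generates the tangent space, the expansion on the diagonal is due to Ben Arous \cite{BA}. Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT} extended it near the diagonal, for drifts spanned by the $V_i$ and their first brackets. Gaussian bounds in this setting, for horizontal drifts, go back to \cite{JS,KS}. In the symmetric case, the optimal constant follows from the method of Davies \cite{Dav,Stu}.

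For genuine drifts, the closest results known to us, besides \cite{Per}, are the following.
\begin{itemize}
\item Paoli \cite{Pao} finds the leading term on the diagonal at a zero of the drift, and Barilari and Paoli \cite{BP} treat linear equations. Pigato \cite{Pig} obtains the Gaussian leading term for chains of equations. F\"oldes and Herzog \cite{FH} compute scaling limits for polynomial drifts with additive noise.
\item Gaussian upper bounds, with unspecified constants, are known for Kolmogorov-type operators \cite{DM,LP}. For the Geman--Yor process, Cibelli, Polidoro and Rossi \cite{CPR} use the Hamilton--Jacobi equation to bound the kernel in terms of the cost of a shifted point, again with an unspecified constant. Lower bounds in terms of the cost, on homogeneous groups and under a controllability assumption, are given in \cite{BoP}.
\item The estimates of \cite{RS,NSW} on fundamental solutions allow a drift of weight two. They essentially contain the bound $u\leq C/\Lambda$, which we do not claim as new.
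\end{itemize}

Several of our tools are borrowed. The Duhamel scheme and the idea of the spaces $\Psi^a$ come from \cite{Per}. The lifting to a free nilpotent group is that of Rothschild and Stein \cite{RS}; see also \cite{AMY} for its use near singular points. The approximate diffusion is the exponential approximation of Castell \cite{Cas}, and privileged coordinates are classical \cite{BS,Bel}. The positivity statement is a relative of the criterion of Ben Arous and L\'eandre \cite{BAL}. The weighted $L^2$ estimate of section~\ref{sec:Gaussian} follows \cite{Dav,CPR}. The extrapolation argument that turns it into a pointwise bound, with no shift and no loss in the constant, appears to be new.

\section{Strategy and notations}

We assume (U) except in section~\ref{sec:expansions} and the appendix. If $M$ is compact, we fix a finite atlas and a Riemannian metric with volume $\dd p$. Constants never depend on $t$, $p_0$ or $p$. We write $\langle\xi\rangle=1+|\xi|$. For a linear map $A$ with $d$-dimensional target, $\Jac A:=\det(AA^*)^{1/2}$. It is comparable to the largest $d\times d$ minor of $A$, and $\Jac(AB)\leq\|B\|^d\Jac A$.

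\subsection{Approximate diffusion}\label{ssec:approx}

Grade by weight the free associative algebra on $e_0,\dots,e_m$, and let $\g$ be the space of its Lie elements of weight at most $r$. It is a nilpotent group, where $\xi\eta$ is the part of weight at most $r$ of $\log(\mathsf e^\xi\mathsf e^\eta)$. Choose a basis $(e_\alpha)$ consisting of $e_0,\dots,e_m$ and further iterated brackets, and declare it orthonormal. Let $|\alpha|$ be the weight of $e_\alpha$, and $X_\alpha$ the corresponding left-invariant field. The dilations $\delta_\tau e_\alpha=\tau^{|\alpha|}e_\alpha$, $\tau\neq0$, are automorphisms. The coordinate $\tim(\xi)$ along $e_0$ is a group morphism. We set $\n=\ker\tim$ and $D=\sum_{\alpha\neq0}|\alpha|$.

Let $\beta$ be the algebra morphism sending $e_i$ to $V_i$, and write $Y_\alpha=\beta(e_\alpha)$ and $\beta_p\xi=\beta(\xi)(p)$. Let $\varphi_\xi$ be the time one flow of $\beta(\xi)$, and
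\[ \Theta_p(\xi):=\varphi_\xi(p),\qquad\bar\Theta_{(t,p)}(\xi):=\big(t+\tim(\xi),\Theta_p(\xi)\big). \]
As before, $\bar Y_0=\bar V_0$, and $\bar Y_\alpha=Y_\alpha$ otherwise. We work in a ball $B_\rho\subset\g$, whose radius $\rho\leq1$ may be taken as small as we like.

The universal model is the solution of
\[ \dd\xi_t=X_0(\xi_t)\,\dd t+\sum_{i=1}^mX_i(\xi_t)\circ\dd W^i_t,\qquad\xi_0=0. \]
It satisfies $\tim(\xi_t)=t$, and $\mathsf e^{\xi_1}$ agrees with $\sum_IW^Ie_{i_1}\cdots e_{i_k}$ up to weight $r$. Fix a cutoff $\chi\in C_c^\infty(B_{\rho/2})$, with values in $[0,1]$ and equal to $1$ near $0$. We define $\widetilde u$ by
\[ \int\widetilde u_t(p_0,p)f(p)\,\dd p=\mathbb E\big[\chi(\xi_t)f\big(\Theta_{p_0}(\xi_t)\big)\big]. \]

\subsection{Scalings}

By (U), every bracket, and indeed every vector field bounded with its derivatives, is a combination of the $V_{[I]}$, $|I|\leq s$, $I\neq(0)$, with coefficients in $C_b^\infty$. Hence, for $\tau,\lambda\in(0,1]$,
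\begin{equation}\label{eq:Lambda}
\Lambda(p,\tau)\asymp\Lambda_r(p,\tau):=\Jac\big(\beta_p\delta_\tau|_\n\big),\qquad
\Lambda(p,\lambda\tau)\geq\lambda^{ds}\Lambda(p,\tau),\qquad c\tau^{ds}\leq\Lambda(p,\tau)\leq C.
\end{equation}

A function of $(\tau,p,\xi)$, defined for $|\tau|\leq1$ and $\delta_\tau\xi\in B_\rho$, is \emph{tame} if it is smooth and each of its derivatives is bounded by a polynomial in $|\xi|$. A function on $\g$ \emph{vanishes to weighted order $n$} if its Taylor series at $0$ contains only monomials of weighted degree at least $n$. If $f\in C_b^\infty(M\times B_\rho)$ has this property for every $p$, Taylor's formula writes it as a finite sum of such monomials times functions in $C_b^\infty$. Thus $\tau^{-n}f(p,\delta_\tau\xi)$ is tame.

A differential operator $\mathcal D$ on $B_\rho$, depending on $p$, has \emph{degree $n$} if $\tau^n\delta_\tau^*\mathcal D$ has tame coefficients. Degrees add under composition and are preserved by adjoints. The field $X_\alpha$ has degree $|\alpha|$.

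\subsection{Function spaces}

\begin{definition}
Let $\check A(\tau,p_0,\zeta)$ be smooth on $[0,1]\times M\times\n$ and zero unless $|\delta_\tau(e_0+\zeta)|\leq\rho/2$. Suppose that all its derivatives decrease rapidly in $\zeta$, uniformly in $(\tau,p_0)$. We write $\Psi^a$ for the space of kernels $A$ defined from such a function by
\begin{equation}\label{eq:Psi}
\int A_t(p_0,p)f(p)\,\dd p=t^{a-1}\int_\n\check A(\tau,p_0,\zeta)\,f\big(F_{\tau,p_0}(\zeta)\big)\,\dd\zeta,
\end{equation}
where $\tau=\sqrt t$ and $F_{\tau,p_0}(\zeta):=\Theta_{p_0}(\delta_\tau(e_0+\zeta))$.
\end{definition}

Equivalently, $A\,\dd t\,\dd p$ is the image under $\bar\Theta_{(0,p_0)}$ of the measure $\mathsf A\,\dd\xi$ on $\{\tim>0\}$, where
\[ \mathsf A\big(p_0,\delta_\tau(e_0+\zeta)\big)=\tau^{2a-2-D}\check A(\tau,p_0,\zeta). \]
We call $\mathsf A$ a \emph{lift} of $A$. For small $\rho$, the maps $F_{\tau,p_0}$ are submersions, so $A$ is smooth for $t>0$. Clearly $\Psi^a\subset\Psi^{a-1/2}$, and $\Psi^a$ is stable under multiplication by $C_b^\infty$ functions of $p_0$ or of $p$. The space and space-time convolutions are
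\[ (A_t\star B_{t'})(p_0,p)=\int A_t(p_0,q)B_{t'}(q,p)\,\dd q,\qquad(A*B)_t=\int_0^tA_{t'}\star B_{t-t'}\,\dd t'. \]

\subsection{Outline}

Section~\ref{sec:calculus} estimates the kernels in $\Psi^a$. Section~\ref{sec:approx} shows that $\widetilde u\in\Psi^1$ and $E\in\Psi^\kappa$, from which section~\ref{sec:series} deduces Theorem~\ref{mth:Duhamel}. Letting $r$ grow, we obtain Theorem~\ref{mth:expansion} and its consequences in section~\ref{sec:expansions}. Theorem~\ref{mth:Gaussian} is proved in section~\ref{sec:Gaussian}.

\section{Kernel calculus}\label{sec:calculus}

\subsection{Lifting}

\begin{lemma}\label{lem:lift}
For small $\rho$, there exist invertible endomorphisms $R_p(\xi)$ and $S_p(\xi)$ of $\g$, smooth in $(p,\xi)\in M\times B_\rho$ and equal to the identity at $\xi=0$, such that $\tim\circ R=\tim\circ S=\tim$ and
\begin{equation}\label{eq:RS}
\dd\Theta_p(\xi)\,R_p(\xi)=\beta_{\Theta_p(\xi)},\qquad\dd\Theta_p(\xi)\,S_p(\xi)=\dd\varphi_\xi(p)\,\beta_p.
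\end{equation}
The rescaled maps $R^\tau_p(\xi):=\delta_\tau^{-1}R_p(\delta_\tau\xi)\delta_\tau$ and $S^\tau_p(\xi):=\delta_\tau^{-1}S_p(\delta_\tau\xi)\delta_\tau$ are tame, and so are their inverses. Moreover, $R_p^\tau(\xi)e_\alpha-X_\alpha(\xi)$ is $\tau^{2\kappa}$ times a tame function.
\end{lemma}

\begin{proof}
Let $f$ be a smooth function on $M$. The Taylor series in $(\xi,\eta)$ of $f(\varphi_\eta\varphi_\xi p)$ and $f(\varphi_{\xi\eta}p)$ are $\beta(\mathsf e^\xi\mathsf e^\eta)f(p)$ and $\beta(\mathsf e^{\xi\eta})f(p)$. By definition of the group law, they agree up to weighted degree $r$. So, in a chart, $\varphi_\eta\varphi_\xi p-\varphi_{\xi\eta}p$ vanishes to weighted order $r+1$.

Let $\mathfrak k_p$ be the orthogonal complement of the kernel of $\beta_p$ in the part of $\n$ of weight at most $s$. By (U), it depends smoothly on $p$, and $\beta_p:\mathfrak k_p\to T_pM$ has a bounded inverse. For small $\xi$ and $\eta$, the implicit function theorem gives a unique small $\epsilon=\epsilon_p(\xi,\eta)\in\mathfrak k_p$ such that
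\begin{equation}\label{eq:product}
\Theta_p(\xi\eta+\epsilon)=\varphi_\eta\varphi_\xi(p).
\end{equation}
The function $\epsilon$ is bounded with all its derivatives, and is zero if $\xi=0$ or $\eta=0$. It is the product of a smooth matrix with the difference above, so it vanishes to weighted order $r+1$.

Let $R_p(\xi)$ be the derivative of $\xi\eta+\epsilon_p(\xi,\eta)$ at $\eta=0$, and $S_p(\xi)$ that of $\eta\xi+\epsilon_p(\eta,\xi)$. They preserve $\tim$, and differentiating \eqref{eq:product} gives \eqref{eq:RS}. The contribution of the group law is polynomial and unchanged by the rescaling; for $R$ it is $e_\alpha\mapsto X_\alpha$. The contribution of $\epsilon$ to the entry $(\alpha',\alpha)$ vanishes to weighted order $r+1-|\alpha|$, and is zero unless $|\alpha'|\leq s$. After rescaling, it is $\tau^{r+1-|\alpha'|}$ times a tame function, and $r+1-|\alpha'|\geq2\kappa$. Finally, the rescaling preserves determinants, which are at least $1/2$ for small $\rho$. The inverses are then tame by Cramer's rule.
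\end{proof}

Write $q=\Theta_p(\delta_\tau\xi)$ and $T=\dd\varphi_{\delta_\tau\xi}(p)$, so that $|\det T|\asymp1$. The relations \eqref{eq:RS} give
\begin{equation}\label{eq:differential}
\dd(\Theta_p\circ\delta_\tau)(\xi)=T\beta_p\delta_\tau\,(S^\tau)^{-1}=\beta_q\delta_\tau\,(R^\tau)^{-1}.
\end{equation}
Since $R^\tau$ and $S^\tau$ preserve $\n$, we deduce that for $\tau\in(0,1]$ and $\delta_\tau\xi\in B_\rho$,
\begin{equation}\label{eq:Jac}
\frac{\Jac\big(\dd(\Theta_p\circ\delta_\tau)(\xi)|_\n\big)}{\Lambda(p,\tau)}\quad\text{and}\quad\frac{\Lambda(q,\tau)}{\Lambda(p,\tau)}
\quad\text{lie in}\quad\big[C^{-1}\langle\xi\rangle^{-C},\,C\langle\xi\rangle^C\big].
\end{equation}
For small $\xi$, the same identity gives $\Lambda_r(q,\tau)=(1+O(|\xi|))\Lambda_r(p,\tau)$. Therefore
\begin{equation}\label{eq:logLambda}
|V_0\log\Lambda_r(\cdot,\tau)|\leq C\tau^{-2},\qquad|V_i\log\Lambda_r(\cdot,\tau)|\leq C\tau^{-1}\quad(i\geq1).
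\end{equation}

\subsection{Size of the kernels}

The next lemma is where uniformity across singular points is obtained.

\begin{lemma}\label{lem:sup}
Let $F(\zeta)=\Theta_p(\delta_\tau(\pm e_0+\zeta))$, defined for those $\zeta\in\n$ such that $\delta_\tau(\pm e_0+\zeta)\in B_\rho$. For $K$ large, the image of $\langle\zeta\rangle^{-K}\dd\zeta$ under $F$ has density at most $C/\Lambda(p,\tau)$, for all $p$ and all $\tau\in(0,1]$. In particular, every $A\in\Psi^a$ satisfies
\[ |A_t(p_0,p)|\leq Ct^{a-1}/\Lambda(p_0,\sqrt t). \]
\end{lemma}

\begin{proof}
In $B_\rho$, the map $\Theta_p$ is injective with Jacobian bounded below on every plane parallel to $\mathfrak k_p$. Hence the image of $\dd\zeta$ has density at most $C\tau^{-D}$. As $\Lambda$ is bounded, this settles the case where $\tau$ is bounded below. If $K\geq2D$, it also settles the contribution of $\{|\zeta|>\tau^{-1/2}\}$.

Split the remaining region into pieces $\Omega_J$, where $J$ is the set of $d$ coordinates for which $|\det\partial_JF|$ is largest. By \eqref{eq:Jac} and \eqref{eq:Lambda}, there is an integer $b\geq1$ such that, for small $\tau$,
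\[ |\det\partial_JF|\geq c\langle\zeta\rangle^{-C}\Lambda(p,\tau)\geq\tau^b\quad\text{on }\Omega_J. \]
The contribution of $\Omega_J$ to the density at $q$ is
\[ \int\sum_{\zeta_J\,:\ \zeta\in\Omega_J,\ F(\zeta)=q}\frac{\langle\zeta\rangle^{-K}}{|\det\partial_JF(\zeta)|}\,\dd\zeta_{J^c}. \]
It therefore suffices to bound the number of terms in the sum by a constant.

Fix $\zeta_{J^c}$ and use the variable $x=\delta_\tau\zeta_J\in\R^d$. In a chart, the equation becomes $g(x)=0$, where $g$ has uniformly bounded derivatives. The solutions $x_*$ to be counted satisfy $|x_*|\leq\tau^{1/2}$ and $|\det\dd g(x_*)|\geq\tau^b$, so that $\|\dd g(x_*)^{-1}\|\leq C\tau^{-b}$. For a small constant $c$, we thus have $\|\dd g(x_*)^{-1}\dd g-\mathrm{id}\|\leq1/4$ on $B(x_*,3c\tau^b)$. Then $g$ is injective on this ball, so the closed balls $\overline B(x_*,c\tau^b)$ are pairwise disjoint.

Let $g_n$ be the Taylor polynomial of $g$ at $0$ of degree $n=4b+1$. On these balls, $g-g_n$ and its differential are $O(\tau^{2b+1/2})$. For small $\tau$, the map $x\mapsto x-\dd g(x_*)^{-1}g_n(x)$ is therefore a contraction of $\overline B(x_*,c\tau^b)$ into itself. Each ball thus contains a non-degenerate zero of $g_n$. By B\'ezout's theorem, there are at most $n^d$ such zeros.
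\end{proof}

\subsection{Derivatives and convolutions}

We view $A_{t-t_0}(p_0,p)$ as a function of a \emph{source} $(t_0,p_0)$ and a \emph{target} $(t,p)$ in $\R\times M$.

\begin{lemma}\label{lem:derivatives}
Let $A\in\Psi^a$ have lift $\mathsf A$.
\begin{enumerate}
\item If $\mathcal D$ has degree $n$, then $\mathcal D\mathsf A$ is a lift of an element of $\Psi^{a-n/2}$.
\item Whether it acts on the source or on the target, $\bar Y_\alpha$ maps $\Psi^a$ into $\Psi^{a-|\alpha|/2}$.
\item The derivatives of $A$ of order $\ell$ in $(t,p_0,p)$ are $O(t^{a-1-\ell s-ds/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\alpha\neq0$, the operator $\tau^{|\alpha|}\partial_{\xi_\alpha}$ acts on $\check A$ as $\partial_{\zeta_\alpha}$. The operator $\tau^2\partial_\tim$ acts as $\frac12(2a-2-D+\tau\partial_\tau-\sum|\alpha|\zeta_\alpha\partial_{\zeta_\alpha})$. These operations preserve the class of admissible $\check A$, and so does multiplication by a tame function. This proves (1).

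The fields $Re_\alpha$ and $Se_\alpha$ have degree $|\alpha|$. For a test function $f$ on $\R\times M$, the relations \eqref{eq:RS} say that $(\bar Y_\alpha f)\circ\bar\Theta=(Re_\alpha)(f\circ\bar\Theta)$, and that the derivative of $f\circ\bar\Theta$ along $\bar Y_\alpha$ in the source is $(Se_\alpha)(f\circ\bar\Theta)$. We integrate by parts. On the target side, $\bar Y_\alpha^*A=-\bar Y_\alpha A-(\Div Y_\alpha)A$ has lift $(Re_\alpha)^*\mathsf A$. On the source side, $\bar Y_\alpha A$ has lift $(Se_\alpha)^*\mathsf A+Y_\alpha\mathsf A$, where the last derivative is taken in $p_0$. This proves (2).

By (U) and (2), each derivative in $t$, $p_0$ or $p$ maps $\Psi^a$ into $\Psi^{a-s}$. So (3) follows from Lemma~\ref{lem:sup} and \eqref{eq:Lambda}.
\end{proof}

\begin{lemma}\label{lem:operators}
Let $A\in\Psi^a$. Left and right space convolution with $(t\partial_t)^nA_t$ map $C_b^{\ell+n}(M)$ into $C_b^\ell(M)$, with norm $O(t^{a-1})$. Moreover, for $t\leq\tau^2\leq1$,
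\[ \int|A_t(q,p)|\,\dd q\leq Ct^{a-1},\qquad\int\frac{|A_t(p_0,q)|}{\Lambda(q,\tau)}\,\dd q\leq\frac{Ct^{a-1}}{\Lambda(p_0,\tau)}. \]
\end{lemma}

\begin{proof}
One convolution is given by \eqref{eq:Psi}. Writing $\xi=\delta_{\sqrt t}(e_0+\zeta)$ and changing variables, the other one is
\[ \int f(q)A_t(q,p)\,\dd q=t^{a-1}\int_\n\check A(\sqrt t,\varphi_{-\xi}p,\zeta)\,f(\varphi_{-\xi}p)\,|\det\dd\varphi_{-\xi}(p)|\,\dd\zeta. \]
The flows have bounded derivatives, so we may differentiate both formulas under the integral sign. This gives the first claim. Its case $\ell=n=0$ is the first inequality. The second inequality follows from \eqref{eq:Psi} and from \eqref{eq:Jac} applied at the point $\delta_{\sqrt t/\tau}(e_0+\zeta)$.
\end{proof}

\section{Study of the approximation}\label{sec:approx}

Let $\mathcal L=X_0+\frac12\sum_{i=1}^mX_i^2$ be the generator of $\xi_t$. The following argument is classical; compare \cite{Fol}.

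\begin{proposition}\label{prop:gamma}
The variable $\xi_1-e_0$ has a Schwartz density $\gamma$ on $\n$, and $\gamma\circ\delta_{-1}=\gamma$. Consequently, $\widetilde u\in\Psi^1$.
\end{proposition}

\begin{proof}
By It\^o's formula, the locally finite measure $\Gamma=\int_0^\infty\mathbb P(\xi_t\in\cdot)\,\dd t$ satisfies $\mathcal L^*\Gamma=0$ on $\g\setminus\{0\}$. By H\"ormander's theorem \cite{Hor}, it has a smooth density there. This density is zero on $\{\tim<0\}$, so it vanishes to infinite order on $\n\setminus\{0\}$. Brownian scaling gives $\Gamma\circ\delta_\lambda=\lambda^{-D}\Gamma$ for $\lambda>0$, and shows that $\Gamma(te_0+\cdot)$ is the density of $\xi_t-te_0$ for every $t>0$.

Set $\gamma=\Gamma(e_0+\cdot)$. For $\lambda=\max|\zeta_\alpha|^{1/|\alpha|}\geq1$, we have
\[ \gamma(\zeta)=\lambda^{-D}\,\Gamma\big(\lambda^{-2}e_0+\delta_{1/\lambda}\zeta\big), \]
with similar identities for the derivatives. The argument of $\Gamma$ lies within $\lambda^{-2}$ of a compact subset of $\n\setminus\{0\}$, so all these quantities decrease rapidly. The symmetry comes from $W\mapsto-W$. Finally, $\widetilde u$ has lift $\chi\Gamma$, which corresponds to $a=1$ and $\check A=\chi(\delta_\tau(e_0+\zeta))\gamma(\zeta)$.
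\end{proof}

\begin{proposition}\label{prop:error}
The error $E$ belongs to $\Psi^\kappa$.
\end{proposition}

\begin{proof}
Set $Z_i=R_{p_0}e_i$ and $\widetilde{\mathcal L}=Z_0+\frac12\sum_{i=1}^mZ_i^2$. By \eqref{eq:RS}, we have $((\partial_t+L)f)\circ\bar\Theta=\widetilde{\mathcal L}(f\circ\bar\Theta)$. Since $\mathcal L^*\Gamma=0$ on $\{\tim>0\}$, the kernel $E=(\partial_t+L)^*\widetilde u$ has lift
\[ \widetilde{\mathcal L}^*(\chi\Gamma)=(\widetilde{\mathcal L}-\mathcal L)^*(\chi\Gamma)+[\mathcal L^*,\chi]\,\Gamma. \]
By Lemma~\ref{lem:lift}, $Z_i-X_i$ has degree $|i|-2\kappa$, so $\widetilde{\mathcal L}-\mathcal L$ has degree $2-2\kappa$. The same is true of $[\mathcal L^*,\chi]$, whose coefficients vanish near $0$ and outside $B_{\rho/2}$. We conclude as in Lemma~\ref{lem:derivatives}(1).
\end{proof}

\section{Convergence of the series}\label{sec:series}

\begin{proof}[Proof of Theorem~\ref{mth:Duhamel}]
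\emph{The identity.} Let $f\in C_c^\infty(M)$. Under (U), the function $\mathsf e^{tL}f$ is smooth with bounded derivatives for $t\leq1$, and it solves the backward equation. Hence
\[ \frac{\dd}{\dd t'}\int\widetilde u_{t'}(p_0,q)\,\mathsf e^{(t-t')L}f(q)\,\dd q=-\int E_{t'}(p_0,q)\,\mathsf e^{(t-t')L}f(q)\,\dd q. \]
Integrating over $(0,t)$ gives $u=\widetilde u+E*u$, as an identity between measures in $p$. Since $\kappa\geq1$, the total variation of $E_t(p_0,\cdot)$ is bounded. After $k$ iterations, the remainder $(E*)^ku$ therefore has total variation at most $C^k/k!$, and the series converges to $u$ in total variation.
\medskip

\emph{The size of the terms.} Write $A^0=\dots=A^{k-1}=E$ and $A^k=\widetilde u$. Then
\begin{equation}\label{eq:simplex}
\big((E*)^k\widetilde u\big)_t=t^k\int A^0_{t\sigma_0}\star\dots\star A^k_{t\sigma_k}\,\dd\sigma,
\end{equation}
where the simplex $\{\sigma_i>0,\ \sum\sigma_i=1\}$ has measure $1/k!$. For each $\sigma$, choose an index $j$ with $\sigma_j\geq1/(k+1)$. Let $a_j\geq1$ be the exponent of $A^j$. By Lemma~\ref{lem:sup} and \eqref{eq:Lambda},
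\[ |A^j_{t\sigma_j}(q,q')|\leq C(k+1)^{ds/2}\,t^{a_j-1}/\Lambda(q,\sqrt t). \]
We integrate out the factors to the right of $A^j$ with the first inequality of Lemma~\ref{lem:operators}. We then integrate out those to its left with the second one, taking $\tau=\sqrt t$. The integrand in \eqref{eq:simplex} is thus at most $C^{k+1}t^{(\kappa-1)k}/\Lambda(p_0,\sqrt t)$, which gives \eqref{eq:termbound}.
\medskip

\emph{The derivatives.} The operator $t^n\partial_t^n$ is a polynomial in $t\partial_t$. Applying $(t\partial_t)^n$ to \eqref{eq:simplex}, with $n\leq\ell$, gives a sum of at most $(2k+1)^n$ similar integrals. In each of them $A^i$ is replaced by $(t\partial_t)^{n_i}A^i$, with $\sum n_i\leq n$. By Lemma~\ref{lem:derivatives}(3), the $j$-th factor has $C_b^{2\ell}$ norm in $(q,q')$ at most $C(k+1)^Nt^{a_j-1-N}$, where $N$ depends only on $\ell$, $d$ and $s$. By Lemma~\ref{lem:operators}, every other factor acts with norm at most $Ct^{a_i-1}$, and together they lose at most $\ell$ derivatives. The powers of $k$ are absorbed in $C_\ell^{k+1}$, and the bound follows.
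\end{proof}

\begin{corollary}\label{cor:scaled}
Let each of $\bar Y_{\alpha_1},\dots,\bar Y_{\alpha_n}$ act on either the source or the target. For $t\leq1$,
\[ \big|\bar Y_{\alpha_1}\cdots\bar Y_{\alpha_n}u\big|\leq Ct^{-(|\alpha_1|+\dots+|\alpha_n|)/2}/\Lambda(p_0,\sqrt t). \]
\end{corollary}

\begin{proof}
Increase $r$ until $\kappa\geq N_n$, extending the basis $(e_\alpha)$. Then $u-\widetilde u$ has bounded derivatives up to order $n$, while $\widetilde u$ satisfies the estimate by Lemmas~\ref{lem:derivatives}(2) and~\ref{lem:sup}.
\end{proof}

\begin{corollary}\label{cor:mult}
Let $\zeta$ range over a compact subset of $\{\gamma>0\}$, and let $p=F_{\sqrt t,p_0}(\zeta)$. For small $t$, uniformly in $p_0$ and $\zeta$,
\[ u_t(p_0,p)=\widetilde u_t(p_0,p)\big(1+O(t^\kappa)\big)\asymp1/\Lambda(p_0,\sqrt t). \]
\end{corollary}

\begin{proof}
By \eqref{eq:termbound}, it suffices to show that $\widetilde u_t(p_0,p)\geq c/\Lambda(p_0,\tau)$, where $\tau=\sqrt t$. By the coarea formula, $\widetilde u_t(p_0,p)$ is the integral of $\chi\gamma/\Jac\dd F$ over the fibre $F^{-1}(p)$. For small $t$, the integrand is at least $c/\Lambda(p_0,\tau)$ in a ball of fixed radius around $\zeta$, by \eqref{eq:Jac}. It remains to bound from below the volume of the fibre in this ball.

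For $h\in\n$, follow the field $S^\tau(e_0+\cdot)h$ for unit time, starting from $\zeta$. This defines a map of $h$ which is uniformly bounded in $C^2$ near $0$, and whose differential at $0$ has a bounded inverse. It is therefore uniformly bi-Lipschitz on a ball of fixed radius. By \eqref{eq:differential}, it sends the subspace $\n\cap\ker\beta_{p_0}\delta_\tau$ into the fibre. This subspace has the same dimension as the fibre, which concludes the proof.
\end{proof}

\section{Small time expansions}\label{sec:expansions}

Call a smooth function of $(\tau,z)\in[-1,1]\times\R^n$ a \emph{Schwartz family} if all its derivatives decrease rapidly in $z$, uniformly in $\tau$.

\begin{lemma}\label{lem:push}
Let $a(\tau,\zeta)$ be a Schwartz family, and let $H(\tau,\zeta)\in\R^d$ be smooth near its support. Suppose that, on this support, $1/\Jac\dd_\zeta H$ and all the derivatives of $H$ are bounded by polynomials in $\zeta$. Then the densities of the images of $a(\tau,\cdot)\,\dd\zeta$ under $H(\tau,\cdot)$ form a Schwartz family.
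\end{lemma}

\begin{proof}
The Fourier transform of the image is $\int\mathsf e^{\mathsf i\omega\cdot H}a\,\dd\zeta$. Its derivatives in $(\tau,\omega)$ are sums of integrals of the same form, multiplied by polynomials in $\omega$. The columns $N_j$ of $\dd H^*(\dd H\,\dd H^*)^{-1}$ are vector fields with polynomially bounded derivatives, and $N_j(\omega\cdot H)=\omega_j$. Therefore
\[ \omega_j\int\mathsf e^{\mathsf i\omega\cdot H}a\,\dd\zeta=\mathsf i\int\mathsf e^{\mathsf i\omega\cdot H}\Div(aN_j)\,\dd\zeta. \]
Iterating, we see that the Fourier transforms form a Schwartz family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mth:expansion}]
By Lemma~\ref{lem:local}, we may assume (U). Indeed, the localisation changes the kernel by a smooth function vanishing to infinite order at $t=0$, which can be included in the remainder below.
\medskip

\emph{Expansion.} Let $\chi_0(t,z)$ be a cutoff with small support, equal to $1$ near the origin. For $\tau\neq0$, set
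\[ U(\tau,\check p):=\chi_0(\tau^2,\delta_\tau\check p)\,|\tau|^Q\,u_{\tau^2}\big(p_0,P_{\tau^2}(\delta_\tau\check p)\big). \]
We claim that $U$ extends to a Schwartz family. The expansion is then Taylor's formula in $\tau$, and the parity follows from $U(-\tau,\check p)=U(\tau,\delta_{-1}\check p)$. Fix $\ell$, take $r$ large, and split $u$ into $\widetilde u$ and $u-\widetilde u$.

The derivatives of $u-\widetilde u$ of order at most $\ell$ are $O(t^{\kappa-N_\ell})$, and $|\check p|\leq C|\tau|^{-s}$ on the support of the cutoff. Hence the contribution of $u-\widetilde u$ to $U$, as well as its derivatives up to order $\ell$, is $O(|\tau|^{2\kappa-N}\langle\check p\rangle^{-\ell})$, with $N$ independent of $r$. For $r$ large, it extends to a $C^\ell$ function whose derivatives up to order $\ell$ vanish at $\tau=0$.

We turn to $\widetilde u$. Write $\bar\Theta=\bar\Theta_{(0,p_0)}$, and take $\rho$ so small that $\bar\Theta(\overline{B_\rho})$ lies in the domain of $\psi$. In the Taylor series of $\psi_j\circ\bar\Theta$, the part of weighted degree $n$ is a combination of the numbers $\bar V_I\psi_j(0,p_0)$ with $|I|=n$. Thus $\psi_j\circ\bar\Theta$ vanishes to weighted order $w_j$, and
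\[ H(\tau,\xi):=\delta_\tau^{-1}\,\psi\big(\bar\Theta(\delta_\tau\xi)\big) \]
is tame. By \eqref{eq:Jac} and $\Lambda(p_0,|\tau|)\geq c|\tau|^Q$, we have
\begin{equation}\label{eq:JacH}
\Jac\big(\dd_\xi H|_\n\big)\geq c\langle\xi\rangle^{-C}.
\end{equation}
This holds first for $\tau>0$, then for $\tau<0$ by symmetry, and for $\tau=0$ by continuity. Let $\mathsf j(t,z)$ be the Jacobian of $P_t$. The contribution of $\widetilde u$ to $U$ is the product of $(\chi_0/\mathsf j)(\tau^2,\delta_\tau\check p)$ with the density of the image of $\chi(\delta_\tau(e_0+\zeta))\gamma(\zeta)\,\dd\zeta$ under $H(\tau,e_0+\cdot)$. For $\tau<0$ this uses $\gamma\circ\delta_{-1}=\gamma$. By Lemma~\ref{lem:push}, this contribution is a Schwartz family. As $\ell$ is arbitrary, the claim follows.

For $n\leq r-s$, the $n$-th Taylor coefficient of $\tau\mapsto H(\tau,\xi_1)$ is $\Xi_n$, by the description of $\mathsf e^{\xi_1}$ in section~\ref{ssec:approx}. So for $f\in C_c^\infty(\R^d)$ we have the identity of formal power series
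\begin{equation}\label{eq:coefficients}
\int f(\check p)\,\mathsf j(\tau^2,\delta_\tau\check p)\sum_n\tau^n\check u_n(\check p)\,\dd\check p=\mathbb E\Big[f\Big(\sum_n\tau^n\Xi_n\Big)\Big].
\end{equation}
It determines all the coefficients. In particular, $\check u_0$ is the density of $\Xi_0$.
\medskip

\emph{Positivity.} The polynomial map $\widehat H(\xi):=(\tim(\xi),H(0,\xi))$ commutes with the dilations, where time has weight $2$. It is a submersion by \eqref{eq:JacH}, hence it is onto $\R^{1+d}$.

A function $f$ of order at least $n$ vanishes to weighted order $n$ in the coordinates $(t,\psi)$. Otherwise, since $f\circ\bar\Theta$ vanishes to weighted order $n$, the lowest homogeneous part of $f$ would be zero on the image of $\widehat H$. We apply this to $\bar Y_\alpha\psi_j$, which has order at least $w_j-|\alpha|$. By Lemma~\ref{lem:lift},
\[ X_\alpha H_j(0,\cdot)=\lim_{\tau\to0}\tau^{|\alpha|-w_j}(\bar Y_\alpha\psi_j)\circ\bar\Theta\circ\delta_\tau, \]
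and this limit is therefore a polynomial in $\widehat H$. By uniqueness for ordinary differential equations, $\widehat H(\xi\eta)$ depends only on $\widehat H(\xi)$ and $\eta$.

The open set $\mathcal O=\{\Gamma>0\}$ is stable under positive dilations. It is also stable under products, by the Chapman--Kolmogorov equation. The set of $\check p$ such that $(1,\check p)\in\widehat H(\mathcal O)$ is dense in the support of $\check u_0$, and $\check u_0$ is positive on it because $\widehat H$ is a submersion.

Now let $\check p$ be interior to the support, and write $(1,\check p)=\widehat H(\xi)$. By homogeneity, this point is interior to the closure of $\widehat H(\mathcal O)$. The map $\eta\mapsto\widehat H(\xi\eta^{-1})$ is open, and $\mathcal O$ has points arbitrarily close to $0$. Hence $\widehat H(\xi\eta^{-1})=\widehat H(\xi')$ for some $\eta,\xi'\in\mathcal O$. Then $(1,\check p)=\widehat H(\xi'\eta)\in\widehat H(\mathcal O)$, so $\check u_0(\check p)>0$. The reverse inclusion is clear.
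\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:converse}]
By Leibniz's rule, orders add under products. If $f\in C_c^\infty$ has order at least $n$, then $(\partial_t+L)^jf^2$ vanishes at $(0,p_0)$ for $j<n$. Iterating Dynkin's formula gives $\mathbb E[f(t,p_t)^2]=O(t^n)$.

If H\"ormander's condition fails, Lemma~\ref{lem:charts} provides a coordinate of infinite order. By the above, it is $O(t^N)$ in probability at $(t,p_t)$ for every $N$. This proves the second assertion.

Suppose that the condition holds, and that $f$ does not have order at least $n$. Its Taylor series in the coordinates $(t,\psi)$ then has a non-zero lowest part $f_{n'}$, of weighted degree $n'<n$. By Theorem~\ref{mth:expansion},
\[ \liminf_{t\to0}t^{-n'}\mathbb E[f(t,p_t)^2]\geq\int f_{n'}(1,\check p)^2\,\check u_0(\check p)\,\dd\check p>0. \]
So the functions in the statement are exactly those of order at least $n+1$. Their differentials vanish on $\mathcal E^n_{p_0}$. Among them are the $\psi_j$ with $w_j>n$, suitably cut off, whose differentials cut out a space of the same dimension.
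\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surface}]
In Fermi coordinates, the metric is $\varrho^2\dd x^2+\dd y^2$, the volume is $\varrho\,\dd x\,\dd y\,\dd\phi$, and $V_1=\partial_\phi$. Use the coordinates $(t,z,y,\phi)$, where $z=x-t$, with weights $(2,4,3,1)$. Then $\varrho=1-\mathsf Ky^2/2$ up to terms of weighted degree at least $8$, and
\begin{align*}
\bar V_0&=\partial_t+\Big(\frac{\cos\phi}\varrho-1\Big)\partial_z+\sin\phi\,\partial_y+\frac{\partial_y\varrho}\varrho\cos\phi\,\partial_\phi\\
&=\bar V_0^{\mathrm{flat}}+\mathsf K\Big(\frac{y^2}2\partial_z-y\,\partial_\phi\Big)+\cdots.
\end{align*}
The flat field lowers the weighted degree by at most $2$. The curvature term raises it by $2$, and the omitted terms raise it by more. It follows that $\psi=(z,y,\phi)$ is privileged, that $\Xi_0,\dots,\Xi_3$ are those of the flat case, and that $\Xi_4=\Xi_4^{\mathrm{flat}}+\mathsf K\,\Xi'$ for a universal vector $\Xi'$.

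Since $\mathsf j=1+O(\tau^6)$, formula \eqref{eq:coefficients} shows that the coefficients are those of the flat case up to order $3$. At order $4$, they differ by $\mathsf Kv$, where $\int fv=\mathbb E[\nabla f(\Xi_0)\cdot\Xi']$. Only the word $(1,0,0)$ contributes to the $\phi$ component of $\Xi'$, which equals $-\int_0^1\int_0^tW_{t'}\,\dd t'\,\dd t$. Approximating $f=\check\phi^2$ by compactly supported functions gives $\int\check\phi^2v=-1/3$, so $v\neq0$.

Finally, the flat kernel is invariant under $(y,\phi)\mapsto(-y,-\phi)$, which is $\delta_{-1}$. By the parity in Theorem~\ref{mth:expansion}, its odd coefficients vanish.
\end{proof}

\section{Beyond the microscopic scale}\label{sec:Gaussian}

We assume (U) again, and fix $r=s+1$. An energy estimate bounds averages of $u$ in terms of the cost between two sets. The difficulty is that the cost is very irregular: it can be finite at a point and infinite arbitrarily close to it. So the cost between neighbourhoods of $p_0$ and $p$ may be much smaller than $\cost_t(p_0,p)$. Instead, we average over points that are cheaply reached from $p_0$, and over points from which $p$ is cheaply reached. We then recover $u_t(p_0,p)$ by extrapolation.

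\begin{lemma}\label{lem:Gaffney}
Let $\theta\in(0,1)$ and $T\leq1$. If $f,g\in C_c^\infty(M)$ are non-negative and $\cost_T\geq\lambda$ on $\supp f\times\supp g$, then
\[ \iint f(q)\,u_T(q,q')\,g(q')\,\dd q\,\dd q'\leq C_\theta\,\mathsf e^{-\theta\lambda/2}\|f\|_2\|g\|_2. \]
\end{lemma}

\begin{proof}
We may assume that $0\leq\lambda<\infty$. For an integer $n$, set $\Phi_0=\min(\lambda/2,\,n\operatorname{dist}(\cdot,\supp f))$ and
\[ \Phi(t,q):=\inf_{q_0}\Big(\Phi_0(q_0)+\frac12\cost_t(q_0,q)\Big),\qquad\Phi(0,\cdot):=\Phi_0. \]
The zero control shows that $0\leq\Phi\leq\lambda/2$. So only controls of energy at most $\lambda$ matter. Their backward flows are uniformly Lipschitz by Gronwall's lemma, hence $\Phi$ is Lipschitz in $q$.

It is also Lipschitz in $t$. Indeed, by dynamic programming, $\Phi(t+\varepsilon,q)-\Phi(t,q)$ lies between $C\varepsilon$ and $\inf_h\int_0^\varepsilon(\frac12|\dot h|^2-C|\dot h|-C)\geq-C'\varepsilon$, with constants depending on $n$ and $\lambda$. Continuing a path with a constant control $a$ gives $\partial_t\Phi+V_0\Phi+\sum a_iV_i\Phi\leq|a|^2/2$ at every point of differentiability. Optimising over $a$, we get
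\begin{equation}\label{eq:HJ}
\partial_t\Phi+V_0\Phi+\frac12\sum_{i\geq1}(V_i\Phi)^2\leq0\quad\text{almost everywhere}.
\end{equation}

The function $f_t=\int f(q)u_t(q,\cdot)\,\dd q$ solves $\partial_tf_t=L^*f_t$. It is smooth, and of Schwartz class if $M=\R^d$. Set $v=\mathsf e^{\theta\Phi}f_t$ and $b_i=\Div V_i$. Integrating by parts,
\begin{align*}
\frac12\frac\dd{\dd t}\int v^2&=\int\Big(\theta\partial_t\Phi+\theta V_0\Phi-\frac{b_0}2\Big)v^2
-\frac12\sum_{i\geq1}\int\big(V_iv+\theta vV_i\Phi\big)\big(V_iv-\theta vV_i\Phi+b_iv\big)\\
&\leq\int\Big(\theta\partial_t\Phi+\theta V_0\Phi+\sum_{i\geq1}\Big(\frac{\theta^2}2(V_i\Phi)^2+C|V_i\Phi|\Big)+C\Big)v^2.
\end{align*}
By \eqref{eq:HJ} and $\theta^2<\theta$, the right hand side is at most $C_\theta\int v^2$, where $C_\theta$ does not depend on $\Phi$. Since $\Phi_0=0$ on $\supp f$, we obtain $\|\mathsf e^{\theta\Phi(T,\cdot)}f_T\|_2\leq C_\theta\|f\|_2$.

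By the Cauchy--Schwarz inequality, it remains to see that $\inf_{\supp g}\Phi(T,\cdot)\to\lambda/2$ as $n\to\infty$. If not, we find controlled paths of energy at most $\lambda-\varepsilon$ that end in $\supp g$ and start within distance $\lambda/2n$ of $\supp f$. Along a subsequence, the controls converge weakly in $L^2$ and the paths converge uniformly. The limit contradicts $\cost_T\geq\lambda$.
\end{proof}

\begin{lemma}\label{lem:cheap}
There exist a ball $\mathcal B\subset\n$ and $\sigma_0>0$ such that $\cost_{\sigma^2}(q,F_{\sigma,q}(\zeta))\leq C$ for all $q\in M$, $\zeta\in\mathcal B$ and $0<\sigma\leq\sigma_0$.
\end{lemma}

\begin{proof}
We use Krener's argument \cite{Kre}. For $v_j\in e_0+\operatorname{span}(e_1,\dots,e_m)$, consider the product $\pi(t_1,\dots,t_n)=(t_1v_1)\cdots(t_nv_n)$. Suppose that it is an embedding on some open set of positive times, with $n<\dim\g$. The admissible vectors $v$ generate $\g$, so one of the corresponding left-invariant fields is not everywhere tangent to the image. Appending it raises the rank. By induction, we find such a product $\pi$ which is a local diffeomorphism at some positive times $(t_j^*)$. After a dilation, $\sum t_j^*=1$.

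Now replace the left-invariant fields by the fields $R_q^\sigma v_j$, and let $\pi^{\sigma,q}$ be the resulting composition of flows. By Lemma~\ref{lem:lift}, $\pi^{\sigma,q}\to\pi$ in $C^1$ near $(t_j^*)$ as $\sigma\to0$, uniformly in $q$. For small $\sigma$, its image thus contains $e_0+\mathcal B$ for a fixed ball $\mathcal B$, and the corresponding times satisfy $\sum t_j=1$.

If $v=e_0+\sum a_ie_i$, the map $\Theta_q\circ\delta_\sigma$ sends $R_q^\sigma v$ to $\sigma^2V_0+\sigma\sum a_iV_i$. Following this field for time $t_j$ amounts to using the control $\dot h=a/\sigma$ for time $\sigma^2t_j$, at the cost $t_j|a|^2$. The total time is $\sigma^2$, and the total cost is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mth:Gaussian}]
Fix $(t,p_0,p)$, and write $\tau=\sqrt t$, $\cost=\cost_t(p_0,p)$ and $\Lambda=\Lambda(p_0,\tau)$. Let $b$ be a fixed smooth probability density supported in $\mathcal B$, and let $\varepsilon_0\leq\min(\sigma_0,1/2)$ be a small constant. For $0\leq\varepsilon\leq\varepsilon_0$ and $\sigma=\varepsilon\tau$, define
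\[ q=\Theta_{p_0}\big(\delta_\sigma(e_0+\zeta)\big),\qquad q'=\Theta_p\big(-\delta_\sigma(e_0+\zeta')\big),\qquad
G(\varepsilon):=\iint u_{t-2\sigma^2}(q,q')\,b(\zeta)b(\zeta')\,\dd\zeta\,\dd\zeta'. \]
Then $G(0)=u_t(p_0,p)$.
\medskip

\emph{Regularity of $G$.} As $\varepsilon$ varies, the source $(\sigma^2,q)$ and the target $(t-\sigma^2,q')$ move with velocities of the form $\sum c_\alpha(\varepsilon)\tau^{|\alpha|}\bar Y_\alpha$. By \eqref{eq:differential}, the coefficients $c_\alpha$ are the components of $(R^\tau)^{-1}\partial_\varepsilon\xi$, where $\xi=\delta_\varepsilon(e_0+\zeta)$ or $\xi=-\delta_\varepsilon(e_0+\zeta')$. They are therefore bounded with all their derivatives in $\varepsilon$. Moreover, $t-2\sigma^2\geq t/2$, and $\Lambda(q,\tau)\asymp\Lambda$ by \eqref{eq:Jac}. So Corollary~\ref{cor:scaled} gives $|G^{(n)}|\leq C_n/\Lambda$. Taking an $n$-th finite difference, we get for $\varepsilon\leq\varepsilon_0/n$
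\begin{equation}\label{eq:extrapolation}
u_t(p_0,p)\leq\sum_{j=1}^n\binom nj\,G(j\varepsilon)+\frac{C_n\varepsilon^n}\Lambda.
\end{equation}

\emph{Size of $G$.} Let $\varepsilon>0$, and let $f$ and $g$ be the densities of $q$ and $q'$ when $\zeta$ and $\zeta'$ have law $b$. They are smooth and compactly supported. By Lemma~\ref{lem:sup} and \eqref{eq:Lambda},
\[ \|f\|_2^2\leq\sup f\leq\frac{C\varepsilon^{-ds}}\Lambda,\qquad\|g\|_2^2\leq\sup g\leq\frac{C\varepsilon^{-ds}}{\Lambda(p,\tau)}. \]
We have $q=F_{\sigma,p_0}(\zeta)$ and, since $\varphi_{-\xi}=\varphi_\xi^{-1}$, also $p=F_{\sigma,q'}(\zeta')$. Concatenating paths and using Lemma~\ref{lem:cheap}, we find $\cost_{t-2\sigma^2}\geq\cost-C$ on $\supp f\times\supp g$.

If $\cost=\infty$, Lemma~\ref{lem:Gaffney} gives $G(\varepsilon)=0$ for all $\varepsilon>0$, hence $u_t(p_0,p)=0$. Otherwise, integrating \eqref{eq:logLambda} along an almost optimal path gives $\Lambda(p,\tau)\geq c\,\mathsf e^{-C\sqrt\cost}\Lambda$. Lemma~\ref{lem:Gaffney} then yields, for any $\theta'\in(\theta,1)$,
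\[ G(\varepsilon)\leq\frac{C_{\theta'}}\Lambda\,\varepsilon^{-ds}\exp\Big(C\sqrt\cost-\frac{\theta'}2\cost\Big). \]

\emph{Conclusion.} The exponent $ds$ does not depend on $n$. Choose $n$ so large that $\theta'-ds/n>\theta$, and take $\varepsilon=(\varepsilon_0/n)\,\mathsf e^{-\cost/2n}$ in \eqref{eq:extrapolation}. We obtain
\[ u_t(p_0,p)\leq\frac{C_{n,\theta'}}\Lambda\Big(\exp\Big(C\sqrt\cost-\frac{\theta'-ds/n}2\,\cost\Big)+\mathsf e^{-\cost/2}\Big)\leq\frac{C_\theta}\Lambda\,\mathsf e^{-\theta\cost/2}.\qedhere \]
\end{proof}

\appendix

\section{Privileged charts and localisation}

Both lemmas adapt standard arguments; see \cite{BS,Bel} for the first and \cite{CHT} for the second.

\begin{lemma}\label{lem:charts}
Let $Z_1,\dots,Z_{d'}$ be brackets $V_{[I]}$, $I\neq(0)$, of weights $w_1,\dots,w_{d'}$, such that for every $n$ those of weight at most $n$ form a basis of $\mathcal E^n_{p_0}$. Complete them into a frame $Z_1,\dots,Z_d$ at $p_0$, and set $w_j=\infty$ for $j>d'$. Let $\psi(t,\cdot)$ be the local inverse of
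\[ P_t(z)=\mathsf e^{z_dZ_d}\circ\dots\circ\mathsf e^{z_1Z_1}\circ\mathsf e^{tV_0}(p_0). \]
Then $\psi_j$ has order at least $w_j$. In particular, under H\"ormander's condition, $\psi$ is a privileged chart once one coordinate is multiplied by a suitable constant.
\end{lemma}

\begin{proof}
Set $Z_0=\bar V_0$, of weight $2$. The partial derivatives of $f(t,P_t(z))$ at the origin are the numbers $Z_0^{a_0}\cdots Z_d^{a_d}f(0,p_0)$. Hence, at $(0,p_0)$, the function $\psi_j$ is killed by all these ordered monomials except $Z_j$.

We show by induction on $k$ that it is killed at $(0,p_0)$ by every product of $k$ brackets of the $\bar V_i$ of total weight less than $w_j$. The case $k=0$ is clear. Permuting the factors changes the product by shorter products of the same weight, which are covered by the induction hypothesis. The leftmost factor matters only through its value at $(0,p_0)$, so it can be replaced by a linear combination of fields $Z_i$ of no greater weight. We bring each factor to the left in turn, replace it, and finally reorder. This leaves ordered monomials of weight less than $w_j$, which kill $\psi_j$.
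\end{proof}

\begin{lemma}\label{lem:local}
Suppose that H\"ormander's condition holds at $p_0$. There is a system on $\R^d$ satisfying \textup{(U)} which, in a volume-preserving chart, coincides with ours near $p_0$, up to additional noise fields that vanish there. Near $p_0$, the law of $p_t$ has a smooth density. It differs from the kernel of the new system by a smooth function of $(t,p)$ that vanishes to infinite order at $t=0$.
\end{lemma}

\begin{proof}
In such a chart, choose balls $O\Subset O'$ around $p_0$ such that $\mathcal E^s$ has full rank on $\overline{O'}$ for some $s$. Cut off the $V_i$ outside $O'$, and add the noise fields $h\partial_1,\dots,h\partial_d$, where $h$ is smooth, $h=0$ on $O$ and $h=1$ outside $O'$. The new system satisfies (U). It has the same filtration, privileged charts and vectors $\Xi_n$ at $p_0$.

Consider the difference of the two laws as a measure $\mu$ on $\R\times O$, extended by zero to negative times. By It\^o's formula, $(\partial_t-L^*)\mu=0$ on $\R\times O$, because the two Dirac masses at $(0,p_0)$ cancel. By H\"ormander's theorem \cite{Hor}, $\mu$ is smooth. Since it is zero for $t<0$, it vanishes to infinite order at $t=0$.
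\end{proof}

\begin{thebibliography}{99}

\bibitem{AMY} I. Androulidakis, O. Mohsen and R. Yuncken, \emph{A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer--Nourrigat conjecture}, arXiv:2201.12060.

\bibitem{BP} D. Barilari and E. Paoli, \emph{Curvature terms in small time heat kernel expansion for a model class of hypoelliptic H\"ormander operators}, arXiv:1510.04925.

\bibitem{Bel} A. Bella\"iche, \emph{The tangent space in sub-Riemannian geometry}, Progr. Math. 144, Birkh\"auser, 1996.

\bibitem{BA} G. Ben Arous, \emph{D\'eveloppement asymptotique du noyau de la chaleur hypoelliptique sur la diagonale}, Ann. Inst. Fourier 39 (1989).

\bibitem{BAL} G. Ben Arous and R. L\'eandre, \emph{D\'ecroissance exponentielle du noyau de la chaleur sur la diagonale (II)}, Probab. Theory Related Fields 90 (1991).

\bibitem{BS} R. M. Bianchini and G. Stefani, \emph{Graded approximations and controllability along a trajectory}, SIAM J. Control Optim. 28 (1990).

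\bibitem{BoP} U. Boscain and S. Polidoro, \emph{Gaussian estimates for hypoelliptic operators via optimal control}, Rend. Lincei Mat. Appl. 18 (2007).

\bibitem{Cas} F. Castell, \emph{Asymptotic expansion of stochastic flows}, Probab. Theory Related Fields 96 (1993).

\bibitem{CPR} G. Cibelli, S. Polidoro and F. Rossi, \emph{Sharp estimates for Geman--Yor processes and applications to arithmetic average Asian options}, arXiv:1610.07838.

\bibitem{CHT} Y. Colin de Verdi\`ere, L. Hillairet and E. Tr\'elat, \emph{Small-time asymptotics of hypoelliptic heat kernels near the diagonal, nilpotentization and related results}, Ann. H. Lebesgue 4 (2021).

\bibitem{Dav} E. B. Davies, \emph{Explicit constants for Gaussian upper bounds on heat kernels}, Amer. J. Math. 109 (1987).

\bibitem{DM} F. Delarue and S. Menozzi, \emph{Density estimates for a random noise propagating through a chain of differential equations}, J. Funct. Anal. 259 (2010).

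\bibitem{FH} J. F\"oldes and D. P. Herzog, \emph{Small-time asymptotics for hypoelliptic diffusions}, arXiv:2412.11323.

\bibitem{Fol} G. B. Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. 13 (1975).

\bibitem{Hor} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967).

\bibitem{JS} D. Jerison and A. S\'anchez-Calle, \emph{Estimates for the heat kernel for a sum of squares of vector fields}, Indiana Univ. Math. J. 35 (1986).

\bibitem{Kre} A. J. Krener, \emph{A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems}, SIAM J. Control 12 (1974).

\bibitem{KS} S. Kusuoka and D. Stroock, \emph{Applications of the Malliavin calculus, III}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 34 (1987).

\bibitem{LP} A. Lanconelli and A. Pascucci, \emph{Nash estimates and upper bounds for non-homogeneous Kolmogorov equations}, arXiv:1606.06453.

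\bibitem{Mol} S. A. Molchanov, \emph{Diffusion processes and Riemannian geometry}, Russian Math. Surveys 30 (1975).

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I: basic properties}, Acta Math. 155 (1985).

\bibitem{Pao} E. Paoli, \emph{Small time asymptotic on the diagonal for H\"ormander's type hypoelliptic operators}, arXiv:1502.06361.

\bibitem{Per} P. Perruchaud, \emph{Small time expansion for a strictly hypoelliptic kernel}, arXiv:2301.06904.

\bibitem{Pig} P. Pigato, \emph{Density estimates and short-time asymptotics for a hypoelliptic diffusion process}, arXiv:2004.06541.

\bibitem{RS} L. P. Rothschild and E. M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. 137 (1976).

\bibitem{Stu} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces II}, Osaka J. Math. 32 (1995).

\end{thebibliography}

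\end{document}
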